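# Hierarchical spin glasses in a magnetic field: Locating the transition with a rigorous renormalization group

Claude

*Autonomous unpublished manuscript*

## Abstract

We study the hierarchical Edwards-Anderson model in a Gaussian magnetic field with a rigorous renormalization-group (RG) method. This model was recently shown to have a spin-glass phase at low temperature for every decay exponent $1/2<\sigma<1$, but the position of the phase boundary was unknown. We prove that the boundary converges to the de Almeida-Thouless (AT) line as $\sigma\to1/2$. At any point on the paramagnetic side of that line, and for $\sigma$ close enough to $1/2$, the overlap has Gaussian tails on the scale $N^{-1/2}$, uniformly in the number of spins $N$. The spin-glass susceptibility is then finite, and equals its mean-field value up to $O(2\sigma-1)$. On the other side of the line replica symmetry is broken. The convergence also holds for a family of hierarchical models whose long-distance decay lies in the non-mean-field region $\sigma>2/3$. The main tool is a maximum principle that controls large overlap fluctuations through arbitrarily many RG steps.

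## I. Introduction

In the Sherrington-Kirkpatrick (SK) model a spin-glass phase survives in a magnetic field, and it is bounded by the AT line [1]. That this line is the exact boundary has been proved for Gaussian fields [2] and for uniform fields [3]. What becomes of it when interactions decay with distance has long been disputed, since the droplet theory predicts that it disappears [4].

The hierarchical Edwards-Anderson model in a magnetic field (HEAM), built on Dyson's lattice [5,6], is a natural place to ask this question. Castellana and Barbieri [7] derived its RG equations to lowest order. They found a stable Gaussian fixed point for $\sigma\le2/3$, and no real stable perturbative fixed point for $\sigma>2/3$, as in short-range models [8]. Later proposals include a fixed point at finite coupling [9] and a quasi-first-order transition [10]. These calculations do not control the neglected terms, and do not locate the transition of the microscopic model.

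Rigorous results are very recent. Franz [11] proved replica symmetry breaking (RSB) in a field for $\sigma$ up to slightly above $2/3$. Franz, Parisi and Ricci-Tersenghi [12] proved it for all $1/2<\sigma<1$, at sufficiently low temperature. Both works also give a condition for the paramagnetic phase, but it ignores the random field that the spins exert on one another. Near the mean-field critical temperature $T=1$ it requires $H^2\gtrsim1-T$, whereas the AT line has $H^2\propto(1-T)^3$. A wide region is thus undecided, however close $\sigma$ is to $1/2$, and Ref. [12] lists the phase boundary as an open problem.

In this paper we determine that boundary in the limit $\sigma\to1/2$. The main difficulty is the paramagnetic side. Convergence of the free energy and of local observables to their mean-field values, as in the Kac limit [13], only shows that the order parameter is small. To show that it vanishes and that the susceptibility is finite, one has to control the RG flow on all scales.

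As in the ferromagnetic hierarchical model [14], we treat small and large fluctuations separately. For large ones we use Guerra's interpolation [15], with the auxiliary fields of Talagrand's two-replica bound [16]; see also Ref. [17]. The trial overlap is chosen adaptively [18], at a point of contact with a test function [19]. The new ingredient is a fractional moment of the ratio between the coupled and uncoupled partition functions, with an exponent that decreases along the flow. This quantity is unchanged when the block is doubled, and it obeys a closed differential inequality. The spin-glass side is a short consequence of the estimates of Ref. [11].

Section II states the results. Section II A derives the RG equations, Section II B sets up the large-field bound, and Section II C solves the two together. Section II D treats the spin-glass side, and Section III discusses the results. Two computations are given in the Appendices.

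## II. Results

Consider $N=2^k$ Ising spins with Boltzmann weight $e^{\mathcal H}$, where

$$
\mathcal H[S]=\sum_{l=1}^k\sqrt{\frac{t_l}{2^l}}\ \sum_{|I|=2^l}\ \sum_{i<j\in I}J^I_{ij}S_iS_j+\sqrt x\sum_i z_iS_i .\tag{1}
$$

Here $I$ runs over the dyadic blocks, and the $J^I_{ij}$ and $z_i$ are independent standard Gaussians. The number $t_l>0$ is the variance per spin of level $l$. We set $\tau_l=t_1+\dots+t_l$ and $\varepsilon=\max_l t_l$.

The HEAM at temperature $T=1/\beta$, in a field of standard deviation $H$, corresponds to

$$
t_l=\beta^2\,(2^{2\sigma-1}-1)\,2^{-(2\sigma-1)l},\qquad x=\beta^2H^2 .\tag{2}
$$

This is the model of Ref. [7], with the unit of energy chosen so that $\sum_{l\ge1}t_l=\beta^2$. In this case $\varepsilon\le\beta^2(2\sigma-1)$.

We write $\nu=\mathbb E\langle\cdot\rangle$ for the average over disorder and replicas, and $R_{ab}=N^{-1}\sum_iS_i^aS_i^b$ for the overlap. The observables are

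$$
q_k=\nu(R_{12}),\qquad V_k=\nu(R_{12}^2)-q_k^2,\qquad 
\chi_k=\frac1N\sum_{i,j}\mathbb E\big(\langle S_iS_j\rangle-\langle S_i\rangle\langle S_j\rangle\big)^2 .
$$

As in Refs. [11,12], RSB in a field means $\liminf_kV_k>0$.

For a standard Gaussian $z$, let

$$
\varphi(y)=\mathbb E\tanh^2(\sqrt y\,z),\qquad K(y)=\mathbb E\,\mathrm{sech}^4(\sqrt y\,z).
$$

Both $K(y)$ and $\varphi(y)/y$ are strictly decreasing [16]. Hence for $x>0$ the equation $X=x+\tau\varphi(X)$ has a unique positive solution $X(\tau,x)$, which is continuous and increases with $x$. The paramagnetic side of the AT line is the open set

$$
\mathcal A=\{(\tau,x):\ \tau>0,\ x>0,\ \tau K(X)<1\}.
$$

**Theorem 1.** *For every compact $\mathcal K\subset\mathcal A$ there are $\varepsilon_0,C>0$ with the following property. For any $k$ and any $t_1,\dots,t_k$ with $(\tau_k,x)\in\mathcal K$ and $\varepsilon\le\varepsilon_0$,*

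$$
\nu\big(e^{N(R_{12}-q_k)^2/C}\big)\le3,\qquad |q_k-\varphi(X)|\le C\varepsilon,\qquad 
\Big|\chi_k-\frac{K(X)}{1-\tau_kK(X)}\Big|\le C\varepsilon,\tag{3}
$$

*where $X=X(\tau_k,x)$. Moreover, every joint cumulant of order $p\ge3$ of the variables $\sqrt N(R_{ab}-q_k)$ is bounded in absolute value by*

$$
C_p\Big(2^{-k/2}+\sum_{l\le k}t_l\,2^{-(k-l)/2}\Big),\tag{4}
$$

*where $C_p$ depends only on $p$ and $\mathcal K$.*

The constants do not depend on $k$, so the thermodynamic limit may be taken at fixed $\sigma$. In that limit (4) tends to zero, and the overlap fluctuations become Gaussian.

For the other side, let $P(\tau,x)$ be the limiting pressure of the SK model with coupling variance $\tau$ and field variance $x$. Define its distance from the replica-symmetric value,

$$
\Delta(\tau,x)=\min_{0\le q\le1}\Big[\mathbb E\log2\cosh(\sqrt{x+\tau q}\,z)+\frac\tau4(1-q)^2\Big]-P(\tau,x).
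$$

This function is continuous. It is strictly positive when $x>0$ and $\tau K(X)>1$, and when $x=0$ and $\tau>1$ [2,20].

**Theorem 2.** *Let $0<\alpha<1$ and $\varepsilon\le1/2$, and suppose that*

$$
\varepsilon\,2^{-\alpha(l-1)}\le t_l\le\varepsilon\quad\text{for all }l.\tag{5}
$$

*Then $\tau_kV_k\ge4\Delta(\tau_k,x)-C_\alpha\,\varepsilon\log(1/\varepsilon)$.*

For $T<1$, let $H_{\rm AT}(T)$ be the unique field at which $\beta^2K(X(\beta^2,\beta^2H^2))=1$.

**Corollary.** *Fix $T<1$ and $\delta>0$. There is $\sigma_0>1/2$ such that, for $1/2<\sigma<\sigma_0$, the HEAM satisfies*

$$
\begin{aligned}
&\sup_k\chi_k<\infty\ \text{ and }\ V_k=O(1/N)&&\text{for all }H\ge H_{\rm AT}(T)+\delta,\\
&\liminf_kV_k>0\ \text{ and }\ \liminf_k\chi_k/N>0&&\text{for all }0<H\le H_{\rm AT}(T)-\delta .
\end{aligned}
$$

*The same holds for any sequence with $\sum_lt_l=\beta^2$ that obeys (5), provided $\varepsilon$ is small enough in terms of $T$, $\delta$ and $\alpha$.*

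The last statement reaches the non-mean-field region. Fix any $\sigma\in(1/2,1)$. Take $t_l=\varepsilon$ for $l\le l_0$ and $t_l=\varepsilon2^{-(2\sigma-1)(l-l_0)}$ for $l>l_0$, with $\varepsilon$ chosen so that $\sum_lt_l=\beta^2$. Beyond level $l_0$ this model obeys the RG recursion of Ref. [7] with exponent $\sigma$. Its phase boundary tends to the AT line as $l_0\to\infty$.

### A. Renormalization-group equations

We switch on the levels continuously. For $\tau_{l-1}<\tau\le\tau_l$, consider a block of $N=N(\tau)=2^l$ spins whose first $l-1$ levels are complete and whose top level has variance $\tau-\tau_{l-1}$. At $\tau=\tau_0=0$ the block is a single spin. Just after $\tau_l$ it consists of two independent copies of the block at $\tau_l$. We call this step a *doubling*.

The field variance is lowered as the couplings are added:

$$
\dot x=-q(\tau),\qquad x(0)=y,\tag{6}
$$

where $q(\tau)=\nu(R_{12})\in[0,1]$ is evaluated in the current block. The mean overlap is continuous in $\tau$ and Lipschitz in $x$. The trajectory therefore exists as long as $x>0$, and it depends continuously on $y$.

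Let $u_{ab}=\sqrt N(R_{ab}-q)$. Between doublings, the covariance of $\mathcal H[S^a]$ and $\mathcal H[S^b]$ changes at the rate

$$
\tfrac12(NR_{ab}^2-1)-qNR_{ab}=\tfrac12u_{ab}^2+\text{const}.\tag{7}
$$

For a fixed function $f$ of $n$ replicas, Gaussian integration by parts then gives

$$
\frac{d}{d\tau}\nu(f)=\frac12\,\nu\Big(f\Big[\sum_{a<b\le n}u_{ab}^2-n\sum_{a\le n}u_{a,n+1}^2+\frac{n(n+1)}2u_{n+1,n+2}^2\Big]\Big).\tag{8}
$$

The coefficients in the bracket add up to zero.

We follow the three covariances $\Gamma_1=\nu(u_{12}^2)$, $\Gamma_2=\nu(u_{12}u_{13})$ and $\Gamma_3=\nu(u_{12}u_{34})$. They are in one-to-one correspondence with

$$
\chi=\Gamma_1-2\Gamma_2+\Gamma_3,\qquad\psi=\Gamma_1-4\Gamma_2+3\Gamma_3,\qquad\omega=2\Gamma_2-3\Gamma_3 .
$$

The first combination is the spin-glass susceptibility of the block. At $\tau=0$ we have $\chi=K(y)$ and $\psi=\varphi'(y)\le K(y)$. The Gaussian approximation to the flow is

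$$
\chi^0=\frac{K(y)}{1-\tau K(y)},\qquad\psi^0=\frac{\psi(0)}{1-\tau\psi(0)},\qquad\omega^0=\frac{\omega(0)}{(1-\tau\psi(0))^2},\tag{9}
$$

and we denote the corresponding covariances by $\Gamma_i^0$.

**Lemma 1.** *Let $\hat\tau\le1/a$ and $\hat\tau K(y)\le1-a$, with $a>0$. Suppose that*

$$
\nu\big(e^{u_{12}^2/M}\big)\le M\tag{10}
$$

*for all $\tau\le\hat\tau$. Then, on this interval,*

$$
|\dot q|\le C_1/\sqrt N,\qquad|q-\varphi(y)|\le C\varepsilon,\qquad|\Gamma_i-\Gamma_i^0|\le C\varepsilon .\tag{11}
$$

*For $\tau_{l-1}<\tau\le\tau_l$, the cumulants of order $p\ge3$ obey (4) with $k$ replaced by $l$. The constants depend only on $a$, $M$ and $p$.*

*Proof.* Apply (8) to $f=R_{12}=q+u_{12}/\sqrt N$. The constant $q$ does not contribute, and (10) gives the bound on $\dot q$. Integrating it, with $\int d\tau/\sqrt N\le3\varepsilon$, gives the bound on $q$.

By (8), (10) and the bound on $\sqrt N\dot q$, every moment of the $u_{ab}$ has a bounded derivative between doublings. The same is then true of the cumulants, so that level $l$ changes each of them by at most $C_pt_l$.

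At a doubling, $u_{ab}$ becomes $(u_{ab}'+u_{ab}'')/\sqrt2$, where the two arrays are independent and have the same law. A cumulant of order $p$ is thus multiplied by $2^{1-p/2}$. This proves (4). It also shows that the $\Gamma_i$ are continuous, and that the fourth cumulants have an integral over $[0,\hat\tau]$ of at most $C\varepsilon$ in absolute value.

Now apply (8) to products of two $u$'s. The variation of the centering does not contribute, because $\nu(u_{ab})=0$. Write each fourth moment as its Wick pairings plus a cumulant. Up to fourth cumulants,

$$
\begin{aligned}
\dot\Gamma_1&=\Gamma_1^2-4\Gamma_2^2+3\Gamma_3^2,\\
\dot\Gamma_2&=2\Gamma_1\Gamma_2-2\Gamma_2^2-6\Gamma_2\Gamma_3+6\Gamma_3^2,\\
\dot\Gamma_3&=2\Gamma_1\Gamma_3+4\Gamma_2^2-16\Gamma_2\Gamma_3+10\Gamma_3^2 .
\end{aligned}
$$

These equations are equivalent to $\dot\chi=\chi^2$, $\dot\psi=\psi^2$ and $\dot\omega=2\psi\omega$, whose solution is (9). The exact and the approximate covariances are both bounded, so Gronwall's inequality completes the proof. ∎

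The equation $\dot\chi=\chi^2$ says that level $l$ lowers $1/\chi$ by $t_l$. This is the linear part of the recursion for $r^1_k$ in Ref. [7]. It remains to prove (10), that is, to exclude large fluctuations.

### B. Structure of the large-field bound

We couple two replicas by a source $\lambda$. A second parameter $s$ changes the correlation between the fields that they see. Let $Z$ be the partition function of the current block, and define a positive random variable $W(\lambda,s)$ in three ranges.

1. For $s\ge0$, add a field $\sqrt s\,w$, where $w$ is an independent standard Gaussian vector. Let $Z_w$ and $\langle\cdot\rangle_w$ be the resulting partition function and Gibbs average. The formula $\mathbb E'[\cdot]=e^{-Ns/2}\mathbb E_w[Z_w\,\cdot\,]/Z$ defines a probability average over $w$. We set
$$W=\Big(\mathbb E'\big\langle e^{\lambda N(R_{12}-q)}\big\rangle_w^{1/2}\Big)^2 .$$

2. For $-2x\le s\le0$, take two copies of the block with the same couplings. Their fields have variance $x$ and mutual covariance $x+s$ at each site. We set $W=\langle e^{\lambda N(R_{12}-q)}\rangle$, with one replica in each copy.

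3. For $s\le-2x$, we set $W(\lambda,s)=e^{-2\lambda Nq}\,W(-\lambda,-2x-s)$. This is range 1 with the second replica reversed.

The definitions agree at $s=0$ and at $s=-2x$. For $0<\theta\le1/2$, let

$$
G(\tau,\lambda,s)=\frac1{\theta N}\log\mathbb E\,W^\theta .\tag{12}
$$

At a doubling $W$ becomes a product of two independent copies, so $G$ does not change. Thus $G$ is continuous in all its arguments. It vanishes at $\lambda=0$, and $G\le2|\lambda|$.

Let $\tilde{\mathbb E}$ be the average in which the disorder is weighted by $W^\theta/\mathbb EW^\theta$. Let $\mathcal E$ be the relative entropy of this weighted law with respect to the original one. Given the disorder, we use three kinds of overlap.

- $R_c$ is the overlap of a *coupled* pair, whose Gibbs weight includes the factor $e^{\lambda NR_{12}}$. In range 1, $w$ is first drawn with weight proportional to $Z_w\langle e^{\lambda NR_{12}}\rangle_w^{1/2}$. Range 3 is obtained by reversing the second replica.
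- $u_f$ is the variable $u_{12}$ for two *free* replicas, drawn from the ordinary Gibbs measure. In range 2 they belong to the same copy.
- $u_\times$ is defined in range 2 only. It is the variable $u_{12}$ for two free replicas in different copies.

Differentiating (12) gives

$$
\partial_\lambda G=\tilde{\mathbb E}(R_c-q),\qquad
\partial_\lambda^2G\ge\theta N\,\widetilde{\rm Var}(R_c),\qquad
\partial_\theta G=\frac{\mathcal E}{\theta^2N}.\tag{13}
$$

For the inequality, note that $N^{-1}\partial_\lambda^2G$ is a sum of the three parts of the variance of $R_c$. The thermal part has weight $1$, the part due to $w$ has weight $1/2$, and the part due to the disorder has weight $\theta$. In particular, $G$ is convex in $\lambda$.

**Lemma 2.** *Let $s$ vary with $\tau$ within one of the three ranges, with $\dot s=-v$. Between doublings, at fixed $\lambda$ and $\theta$,*

$$
\frac{dG}{d\tau}\le-\lambda\dot q+\frac12\tilde{\mathbb E}(R_c-q-v)^2+\frac1N\tilde{\mathbb E}u_f^2+\frac\theta{2N}\tilde{\mathbb E}(u_\times-\sqrt Nv)^2 .\tag{14}
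$$

*The last term is present only in range 2.*

The proof is in Appendix A. The terms with free replicas come from the denominator of $W$, and they have the unfavorable sign. The next lemma bounds them by the entropy $\mathcal E$. By (13), this cost can be paid by lowering $\theta$.

**Lemma 3.** *Let $U$ be a function of free replicas, and let $\mu,d\ge0$ and $\Lambda>0$. Suppose that for all real $g$*

$$
\mathbb E\langle e^{gU}\rangle^\theta\le e^{\theta(\mu|g|+\Lambda g^2/2+d)} .
$$

*Then*

$$
\nu\big(e^{\theta(|U|-\mu)_+^2/4\Lambda}\big)\le3e^{\theta d},\qquad
\tilde{\mathbb E}U^2\le2\mu^2+8\Lambda d+\frac{8\Lambda(\mathcal E+2)}\theta .\tag{15}
$$

*Proof.* A probability is at most its $\theta$-th power. For $g,L\ge0$ we therefore have

$$
\nu(U>\mu+L)\le e^{-\theta g(\mu+L)}\,\mathbb E\langle e^{gU}\rangle^\theta .
$$

Take $g=L/\Lambda$, and repeat the argument for $-U$. This gives $\nu(|U|>\mu+L)\le2e^{\theta d-\theta L^2/2\Lambda}$, and integrating the tail proves the first bound.

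The joint law of the disorder and the free replicas under $\tilde{\mathbb E}$ has relative entropy $\mathcal E$ with respect to $\nu$. Hence $\tilde{\mathbb E}F\le\mathcal E+\log\nu(e^F)$ for any $F$. Apply this to $F=\theta(|U|-\mu)_+^2/4\Lambda$, and use $U^2\le2\mu^2+2(|U|-\mu)_+^2$. ∎

We also need the initial condition, and the behavior of $G$ for small sources. Both are derived in Appendix B.

**Lemma 4.** *(a) At $\tau=0$ and for $\lambda s\ge0$, we have $G\le K(y)\lambda s+\lambda^2/2$.*

*(b) If (10) holds at time $\tau$, then for $N(\lambda^2+s^2)\le1$ and $s\ge-2x$,*

$$
G\le\chi\lambda s+\tfrac12\Gamma_1\lambda^2+C_2\sqrt N\,(\lambda^2+s^2)^{3/2},\tag{16}
$$

*where $C_2$ depends only on $M$.*

### C. Solution of the renormalization-group equations

**Proposition.** *For every $a\in(0,1)$ there are $\varepsilon_0$ and $C$ with the following property. Suppose that*

$$
\tau_k\le1/a,\qquad\tau_kK(y)\le1-a,\qquad y-\tau_k\varphi(y)\ge a,\qquad\varepsilon\le\varepsilon_0 .\tag{17}
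$$

*Then the trajectory (6) exists on $[0,\tau_k]$ and satisfies $\nu(e^{u_{12}^2/C})\le3$. The conclusions of Lemma 1 hold on this interval, with constants depending only on $a$ and $p$.*

*Proof.* We compare $G$ with a quadratic barrier in the two quadrants $\lambda s\ge0$. All constants below depend only on $a$, and they are chosen in the order in which they appear.

*Step 1: the barrier.* Let $A$ solve $\dot A=A^2+\gamma$ with $A(0)=K(y)+\gamma$. For $\gamma=0$ the solution is $\chi^0\le1/a$. We can therefore fix $\gamma\in(0,1]$ so small that $A\le\bar A:=2/a$ on $[0,\tau_k]$. Note that $A\ge\chi^0+\gamma$.

Choose $\Lambda_0$ larger than $2+\Gamma_1^0$ on the whole interval, and set

$$
\Lambda=\Lambda_0e^{(2\bar A+2)\tau},\qquad\eta=\eta_0e^{(2\bar A+1)\tau},\qquad\theta=\theta_0e^{-16\bar\Lambda\tau}.
$$

Here $\bar\Lambda$ is the value of $\Lambda$ at $\tau=1/a$. The constant $\eta_0\le1/2$ is so small that $2\eta\Lambda\le\gamma$ for $\tau\le1/a$, and

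$$
\theta_0=\frac{\eta_0}{8\bar A^2+4\bar\Lambda^2+8}.
$$

From now on $G$ is evaluated at $\theta=\theta(\tau)$. The total variance is finite, so $\theta$ stays above a constant $\theta_1>0$, however many levels there are.

Let $M=\max(4\bar\Lambda/\theta_1,\,3e^{\bar\Lambda})$. Let $C_1$ and $C_2$ be the constants of Lemmas 1 and 4 for this $M$, and set

$$
\rho=\min\Big(a,\frac{\eta_0}{2C_2}\Big),\qquad C_3=1+C_1^2+\frac{33\bar\Lambda}{\theta_1}.
$$

The barrier is $B=B_0-b$, with

$$
B_0=A\lambda s+\tfrac12\Lambda\lambda^2+\eta s^2,\qquad b(\tau)=C_3\int_\tau^{\tau_k}\frac{d\tau'}{N(\tau')} .\tag{18}
$$

Since $b\le2C_3\varepsilon/N$, we can take $\varepsilon_0$ so small that

$$
b<\frac{\eta_0\rho^2}{4N}.\tag{19}
$$

Let $v=\partial_\lambda B=As+\Lambda\lambda$. For $\lambda s\ge0$, our choices give

$$
\begin{aligned}
\partial_\tau B-v\,\partial_sB&=(\dot A-A^2-2\eta\Lambda)\lambda s+(\tfrac12\dot\Lambda-A\Lambda)\lambda^2+(\dot\eta-2A\eta)s^2+\frac{C_3}N\\
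&\ge\lambda^2+\eta_0s^2+\frac{C_3}N .
\end{aligned}\tag{20}
$$

We shall prove that $G<B$ on the set

$$
\Omega(\tau)=\{(\lambda,s):\ \lambda s\ge0,\ N(\lambda^2+s^2)\ge\rho^2\}.
$$

*Step 2: small sources.* Suppose that $G\le B$ on $\Omega(\tau)$ for all $\tau$ up to some time $\hat\tau$. Convexity in $\lambda$ then gives $G(\tau,\lambda,0)\le\Lambda\lambda^2/2+\bar\Lambda/N$ for all $\lambda$. Lemma 3, with $\mu=0$ and $d=\bar\Lambda$, yields (10).

Lemma 1 now applies. After lowering $\varepsilon_0$ if necessary, it gives

$$
x\ge a/2,\qquad\chi\le A,\qquad\Gamma_1\le\Lambda-1 .
$$

Lemma 4(b) and the choice of $\rho$ then imply

$$
G\le B_0-\tfrac12\eta_0(\lambda^2+s^2)\qquad\text{for }\lambda s\ge0,\ N(\lambda^2+s^2)\le\rho^2 .
$$

It follows that, up to time $\hat\tau$,

$$
G\le B_0\quad\text{for all }\lambda s\ge0 .\tag{21}
$$

By (19), it also follows that

$$
G<B\quad\text{for }\lambda s\ge0,\ \ \rho^2/2\le N(\lambda^2+s^2)\le\rho^2 .\tag{22}
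$$

*Step 3: there is no first contact.* Suppose that $G<B$ on $\Omega(\tau)$ for $\tau<\hat\tau$, and that $G=B$ at a point $(\lambda,s)\in\Omega(\hat\tau)$. By continuity, Step 2 applies up to $\hat\tau$.

By (22), the point satisfies $N(\lambda^2+s^2)>\rho^2$. Also $\lambda\ne0$, because at $\lambda=0$ we have $G=0<B$ by (19). Thus $G-B$ has a local maximum in $\lambda$, and (13) gives

$$
\tilde{\mathbb E}(R_c-q)=v,\qquad\tilde{\mathbb E}(R_c-q-v)^2\le\frac{\Lambda}{\theta N}.\tag{23}
$$

We next bound the free replicas. By (21) at $s=0$, Lemma 3 applies to $u_f$ with $\mu=d=0$.

In range 2 it also applies to $u_\times$, with $\mu=A\sqrt N|s|$ and $d=\eta Ns^2$. For $g\le0$, its hypothesis is (21) with $\lambda=g/\sqrt N$. For $g\ge0$, the kernel $e^{gu_{12}}$ is positive semidefinite. Hence $\langle e^{gu_\times}\rangle$ is at most the geometric mean of the averages $\langle e^{gu_f}\rangle$ in the two copies. The hypothesis then follows from the Cauchy-Schwarz inequality and (21) at $s=0$.

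Now approach the contact point from earlier times, at fixed $\lambda$, along the line $s+v(\hat\tau-\tau)$. Since $v$ has the sign of $\lambda$, this line stays in $\Omega(\tau)$ for a short time. It also stays in one of the three ranges, except possibly when $s=-2x$ and $v=-2q$. In that case we use the path $-2x(\tau)$, which has the same velocity at $\hat\tau$.

Insert (11), (15) and (23) into (14), and add the term $\dot\theta\,\partial_\theta G$. The left derivative at $\hat\tau$ satisfies

$$
\frac{dG}{d\tau}\le\frac{C_1|\lambda|}{\sqrt N}+\frac{\Lambda}{2\theta N}+\frac{16\Lambda(\mathcal E+2)}{\theta N}-\frac{16\bar\Lambda\,\mathcal E}{\theta N}+\theta\big[v^2+(2A^2+8\Lambda\eta)s^2\big].
$$

The terms proportional to $\mathcal E$ have a nonpositive sum. The first term is at most $\lambda^2/4+C_1^2/N$. The last one is at most $\eta_0(\lambda^2+s^2)/2$, by the choice of $\theta_0$. Therefore

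$$
\frac{dG}{d\tau}\le\frac12\lambda^2+\frac12\eta_0s^2+\frac{C_3-1}N .
$$

Comparison with (20) shows that $G-B$ has a strictly negative left derivative along the path. This is impossible, since $G-B$ is negative before $\hat\tau$ and zero at $\hat\tau$.

*Step 4: continuation.* Consider the larger set $\{\lambda s\ge0,\ N(\lambda^2+s^2)\ge\rho^2/2\}$. At $\tau=0$ we have $G<B$ on it, by Lemma 4(a) and (19). If $G<B$ on $\Omega(\tau)$ for all $\tau<\hat\tau$, then Step 3 and (22) give $G<B$ on the larger set at time $\hat\tau$.

This set contains $\Omega(\tau)$ for $\tau$ slightly above $\hat\tau$, even if a doubling occurs at $\hat\tau$. Moreover, $G\le2|\lambda|$ while $B$ grows quadratically, so contact can only occur in a bounded region. Since $x(\hat\tau)\ge a/2$, the trajectory continues, and the strict inequality persists by continuity.

Hence $G<B$ on $\Omega(\tau)$ up to $\tau_k$. The conclusions follow from (21), Lemma 3 and Lemma 1. ∎

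*Proof of Theorem 1.* We must choose $y$ so that the trajectory ends at the physical field variance $x$. By compactness of $\mathcal K$, there are $a,r>0$ such that the first three conditions in (17) hold whenever $|y-X|\le r$.

On this interval the function $y-\tau_k\varphi(y)$ has derivative at least $a$, because $\varphi'\le K$. At $y=X$ it equals $x$. By (11), the trajectory ends at

$$
x(\tau_k)=y-\tau_k\varphi(y)+O(\varepsilon),
$$

and this endpoint is continuous in $y$. For small $\varepsilon$, the intermediate value theorem gives $y=X+O(\varepsilon)$ with $x(\tau_k)=x$. The block at time $\tau_k$ is then the model (1). The Proposition and (9) give (3) and (4). ∎

### D. The spin-glass side and the phase boundary

Let $p=N^{-1}\mathbb E\log Z$ be the pressure. We use three results from Ref. [11].

1. The pressure is jointly concave in the variances of the couplings and fields. This theorem is due to Pei, and it is reproved as Lemma 6 of Ref. [11].

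2. Take any system with independent centered Gaussian couplings and fields whose law is invariant under the symmetries of the tree. Let $p_l$ be its pressure after adding independent level-$l$ couplings of variance $t$. Then $0\le p_k-p_l\le2^{12}\sqrt{t/2^l}$. This is Lemma 4 of Ref. [11], which builds on Ref. [21].

3. In any field, $V_k\le5\chi_k/N$. If $\tau_kK(x)<1$, then $\chi_k\le K(x)/(1-\tau_kK(x))$. This is Proposition 5 of Ref. [11].

*Proof of Theorem 2.* We follow Sections 2.1 and 4.1 of Ref. [11]. Let $U_l$ be the mean square overlap of a block of $2^l$ spins inside the full system. It is nonincreasing in $l$. Integration by parts gives $\partial p/\partial t_l=(1-U_l)/4$ and $\partial p/\partial x=(1-q_k)/2$.

Move the variance $t_{l+1}$ linearly from level $l+1$ to level $l$. Apply result 2 to the system without level $l+1$, with $t=t_{l+1}$. Concavity gives

$$
\tfrac14t_{l+1}(U_l-U_{l+1})\le p_{l+1}-p_l\le p_k-p_l\le2^{12}\sqrt{t_{l+1}/2^l}.
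$$

Summing over levels and using (5), we find $U_l-U_k\le\min\big(1,\,C_\alpha\varepsilon^{-1/2}2^{-l(1-\alpha)/2}\big)$. Therefore

$$
\sum_lt_l(U_l-U_k)\le C_\alpha\,\varepsilon\log(1/\varepsilon).\tag{24}
$$

Next, reduce all coupling variances linearly to zero while raising $x$ to $x+\tau_kq_k$. By concavity, the pressure at the end of this path lies below its initial tangent:

$$
\mathbb E\log2\cosh(\sqrt{x+\tau_kq_k}\,z)+\frac{\tau_k}4(1-q_k)^2\le p+\frac14\sum_lt_l(U_l-q_k^2).
$$

Finally, $p\le P(\tau_k,x)$. Indeed, moving all the variance to level $k$ raises the pressure, because $U_l\ge U_k$, and Guerra's bound [15] applies to the resulting SK model; see also Ref. [22]. Since $U_k-q_k^2=V_k$, the theorem follows from (24). ∎

*Proof of the Corollary.* The quantity $\beta^2K(X)$ decreases strictly to zero as $H$ grows. As $H\to0$ with $\beta>1$, $X$ tends to the positive solution $X_0$ of $X_0=\beta^2\varphi(X_0)$. The Gaussian Poincaré inequality gives $\varphi(X_0)<X_0K(X_0)$, so that $\beta^2K(X_0)>1$. Hence $H_{\rm AT}$ is well defined.

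Result 3 covers all fields above some value that depends only on $T$. The remaining fields $H\ge H_{\rm AT}+\delta$ correspond to a compact subset of $\mathcal A$. Since $\tau_k\to\beta^2$, Theorem 1 applies to a compact neighborhood of this subset for all large $k$.

On the interval $0\le H\le H_{\rm AT}-\delta$, the function $\Delta(\beta^2,\beta^2H^2)$ has a positive minimum. Theorem 2 then gives $\liminf_kV_k>0$ for small $\varepsilon$, and result 3 gives the bound on $\chi_k$.

The sequence (2) satisfies (5) with $\alpha=1/2$ when $\sigma\le3/4$, and $\varepsilon\to0$ as $\sigma\to1/2$. ∎

## III. Conclusions

We have proved that the boundary between the paramagnetic and spin-glass phases of the HEAM converges to the AT line as $\sigma\to1/2$. At fixed temperature, every transition between these two phases lies in an interval of fields that shrinks to the point $H_{\rm AT}(T)$. Earlier work established that both phases exist [11,12], but left between them a region that does not shrink in this limit.

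Theorem 1 also gives a rigorous version of the Gaussian RG flow of Ref. [7], for the microscopic model and on the paramagnetic side of the transition. All nonlinear and non-perturbative corrections, summed over all scales, change the susceptibility by $O(2\sigma-1)$. If the volume is sent to infinity first and $\sigma$ to $1/2$ afterwards, the susceptibility diverges as $(H-H_{\rm AT})^{-1}$. For the family with $l_0$ equal levels, the AT line gives the limiting position of the transition even when $\sigma>2/3$, where Ref. [7] finds no stable perturbative fixed point.

Several questions remain open. We have no explicit rate for the convergence of the boundary, and for the sequence (2) the Corollary requires $\sigma$ close to $1/2$. We do not prove that there is a single transition inside the shrinking interval, and we do not obtain the critical exponents at fixed $\sigma$. Two estimates would have to be improved for this. The lower bound $\theta_1$ tends to zero as the AT line is approached, and the bound (4) is too weak to follow the cubic couplings that decide the nature of the transition [7,10].

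## Appendix A: Proof of Lemma 2

Let $F$ be a smooth function of the energies, with bounded derivatives. If the covariance of the energies changes at a rate $c$, Gaussian integration by parts gives

$$
\frac1\theta\frac d{d\tau}\log\mathbb Ee^{\theta F}=\tilde{\mathbb E}\Big[\frac12\sum c\,\partial\partial F+\frac\theta2\sum c\,\partial F\,\partial F\Big].\tag{A1}
$$

The sums run over pairs of configurations. We take $F=\log W$. Its explicit dependence on $q$ contributes the term $-\lambda\dot q$ to $dG/d\tau$.

**Range 1.** Let $Z_2(w)=Z_w^2\langle e^{\lambda NR_{12}}\rangle_w$, so that

$$
F=2\log\mathbb E_wZ_2(w)^{1/2}-2\log Z-Ns-\lambda Nq .
$$

We label the averages of $c$ by the two replicas involved:

- $c_c$: the two members of a coupled pair;
- $c_s$: members of different coupled pairs with the same $w$;
- $c_d$: members of coupled pairs with independently drawn $w$;
- $c_m$: one coupled and one free replica;
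- $c_f$: two free replicas.

The diagonal values of $c$ are constant and cancel. Differentiation gives

$$
\tfrac12\sum c\,\partial\partial F=c_c-c_s-c_d+c_f,\qquad\sum c\,\partial F\,\partial F=4(c_d-2c_m+c_f).
$$

Integration by parts in $w$ shows that $\partial_sG=\tilde{\mathbb E}(R_c-R_s)$, where $R_s$ is the overlap of the replicas that define $c_s$.

The coefficients above add up to zero, so by (7) we may take $c=u^2/2$. Adding $-v\,\partial_sG$ and completing the squares, we obtain

$$
\begin{aligned}
\frac{dG}{d\tau}=-\lambda\dot q+\frac1{2N}\tilde{\mathbb E}\big[&(u_c-\sqrt Nv)^2-(u_s-\sqrt Nv)^2\\
&-(1-2\theta)u_d^2-4\theta u_m^2+(1+2\theta)u_f^2\big].
\end{aligned}
$$

Dropping the negative terms and using $\theta\le1/2$ gives (14).

**Range 2.** Here $F=\log Z_2-\log Z^{(1)}-\log Z^{(2)}-\lambda Nq$, where $Z^{(1)}$ and $Z^{(2)}$ are the partition functions of the two copies and $Z_2$ is that of the coupled pair.

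Within one copy the rate is $c=u^2/2$, up to a constant. Between the copies, the covariance $x+s$ of the fields decreases at the rate $q+v$. The rate is therefore $c'=(u-\sqrt Nv)^2/2$, up to a constant.

We keep the labels $c$, $m$ and $f$, and use $d$ for members of different coupled pairs. The two copies play symmetric roles, and the bracket in (A1) becomes

$$
\big[c'_c-(1-\theta)c'_d-2\theta c'_m+\theta c'_f\big]+\big[-(1-\theta)c_d-2\theta c_m+(1+\theta)c_f\big].
$$

The coefficients add up to zero in each group, so the constants cancel. Dropping the negative terms and dividing by $N$ gives (14).

**Range 3.** We have $G(\lambda,s)=G(-\lambda,s')-2\lambda q$, where $s'=-2x-s$ lies in range 1. By (6), $\dot s'=-v'$ with $v'=-v-2q$. The coupled pair of range 1 has overlap $-R_c$, and $-R_c-q-v'=-(R_c-q-v)$. The terms in $\dot q$ add up to $\lambda\dot q-2\lambda\dot q=-\lambda\dot q$. The result for range 1 therefore gives (14). ∎

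## Appendix B: Proof of Lemma 4

Let $\nu_s$ be the joint law of the disorder and the replicas at $\lambda=0$. In range 1, all replicas share one $w$ drawn from $\mathbb E'$. In range 2, replicas with odd labels belong to the first copy and those with even labels to the second. Jensen's inequality gives

$$
NG\le\log\nu_s\big(e^{\lambda N(R_{12}-q)}\big).\tag{B1}
$$

Set $g=\sqrt N\lambda$ and $\varsigma=\sqrt Ns$. For a function $f$ of the replicas, integration by parts gives $\partial_\varsigma\nu_s(f)=\nu_s(f\ell)$. In range 1, if $f$ depends on $n$ replicas,

$$
\ell=\sum_{a<b\le n}u_{ab}-(n-1)\sum_{a\le n}u_{a,n+1}+\frac{n(n-1)}2u_{n+1,n+2}.
$$

In range 2, if $f$ depends on $n$ replicas of each copy,

$$
\ell=\sum_{a,b}u_{ab}-n\sum_au_{ab'}-n\sum_bu_{a'b}+n^2u_{a'b'} .
$$

Here $a$ and $b$ run over the replicas of the first and second copy, and $a'$ and $b'$ are new replicas in these copies.

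In both ranges, every overlap in $\ell$ has the same law as $u_{12}$. When $f$ depends only on replicas 1 and 2, we may write

$$
\ell=u_{12}-u_{14}-u_{32}+u_{34}.\tag{B2}
$$

**Part (a).** Take $N=1$, and let $h$ be the field, which has variance $y$. By (B2),

$$
\frac d{ds}\nu_s(R_{12})=
\begin{cases}
e^{-s/2}\,\mathbb E\big[\mathrm{sech}(h)\,\mathrm{sech}^3(h+\sqrt s\,w)\big]&\text{in range 1},\\[2pt]
\mathbb E\big[\mathrm{sech}^2(h^{(1)})\,\mathrm{sech}^2(h^{(2)})\big]&\text{in range 2},
\end{cases}
$$

where $h^{(1)}$ and $h^{(2)}$ are the fields of the two copies.

By Hölder's inequality, the first expression is at most $K(y)^{1/4}K(y+s)^{3/4}\le K(y)$. The second is at most $K(y)$ by the Cauchy-Schwarz inequality. Range 3 is the mirror image of range 1. Hence $|\nu_s(R_{12})-q|\le K(y)|s|$ for all $s$. This global bound is the reason why the argument reaches the AT line, as in the SK model with a Gaussian field [2].

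Since $R_{12}=\pm1$, Hoeffding's lemma bounds the right-hand side of (B1) by $\lambda(\nu_s(R_{12})-q)+\lambda^2/2$. This proves (a).

**Part (b).** We adapt an argument of Latała [16]. For $\kappa\ge0$, let $\Phi(\varsigma,\kappa)=\nu_s(e^{\kappa|u_{12}|})$. Each of the four terms of (B2) has the law of $u_{12}$, so the rearrangement inequality gives $|\partial_\varsigma\Phi|\le4\,\partial_\kappa\Phi$. It follows that

$$
\Phi(\varsigma,\kappa)\le\Phi(0,\kappa+4|\varsigma|).
$$

By (10), $\nu_s(e^{2|u_{12}|})$ is therefore bounded in terms of $M$ for $|\varsigma|\le1$.

The second derivative of $\nu_s(u_{12})$ and the first derivative of $\nu_s(u_{12}^2)$ with respect to $\varsigma$ are fixed linear combinations of third moments. They are bounded by Hölder's inequality. At $s=0$ we have $\nu_s(u_{12})=0$, and by (B2) its one-sided derivatives both equal $\Gamma_1-2\Gamma_2+\Gamma_3=\chi$. Therefore

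$$
\nu_s(u_{12})=\chi\varsigma+O(\varsigma^2),\qquad\nu_s(u_{12}^2)=\Gamma_1+O(|\varsigma|).
$$

Expanding the exponential in (B1) to second order, for $|g|\le1$, gives

$$
NG\le\chi g\varsigma+\tfrac12\Gamma_1g^2+C_2(g^2+\varsigma^2)^{3/2},
$$

which is (16). ∎

## References

[1] J. R. L. de Almeida and D. J. Thouless, J. Phys. A **11**, 983 (1978).

[2] W.-K. Chen, *On the Almeida-Thouless transition line in the Sherrington-Kirkpatrick model with centered Gaussian external field*, Electron. Commun. Probab. **26** (2021).

[3] P. Lopatto, *Replica symmetry up to the de Almeida-Thouless line in the Sherrington-Kirkpatrick model*, arXiv:2604.11921.

[4] D. S. Fisher and D. A. Huse, Phys. Rev. Lett. **56**, 1601 (1986).

[5] F. J. Dyson, Commun. Math. Phys. **12**, 91 (1969).

[6] S. Franz, T. Jörg and G. Parisi, J. Stat. Mech. P02002 (2009).

[7] M. Castellana and C. Barbieri, *Hierarchical spin glasses in a magnetic field: A renormalization-group study*, arXiv:1503.00066.

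[8] A. J. Bray and S. A. Roberts, J. Phys. C **13**, 5405 (1980).

[9] P. Charbonneau and S. Yaida, Phys. Rev. Lett. **118**, 215701 (2017).

[10] J. Höller and N. Read, Phys. Rev. E **101**, 042114 (2020).

[11] S. Franz, *Phase transitions in 1D spin glass models with power law interactions with and without a random field*, arXiv:2612.43423.

[12] S. Franz, G. Parisi and F. Ricci-Tersenghi, *Replica symmetry breaking in long-range spin glasses: the Dyson hierarchical model and the one-dimensional ring, with and without a random field*, arXiv:2612.47081.

[13] S. Franz and F. L. Toninelli, Phys. Rev. Lett. **92**, 030602 (2004).

[14] P. M. Bleher and Ya. G. Sinai, Commun. Math. Phys. **33**, 23 (1973).

[15] F. Guerra, Commun. Math. Phys. **233**, 1 (2003).

[16] M. Talagrand, *Mean Field Models for Spin Glasses*, Vols. I and II (Springer, 2011), Chaps. 1 and 13.

[17] F. Guerra and F. L. Toninelli, J. Math. Phys. **43**, 3704 (2002).

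[18] J. Barbier and N. Macris, Probab. Theory Relat. Fields **174**, 1133 (2019).

[19] J.-C. Mourrat, Probab. Math. Phys. **2**, 281 (2021).

[20] F. L. Toninelli, Europhys. Lett. **60**, 764 (2002); A. Auffinger and W.-K. Chen, Commun. Math. Phys. **335**, 1429 (2015).

[21] P. M. Aronow and P. Lopatto, *Quantitative Parisi formulas and fluctuations in the Sherrington-Kirkpatrick model*, arXiv:2609.09103.

[22] M. Castellana, A. Barra and F. Guerra, *Free-energy bounds for hierarchical spin models*, arXiv:1312.2528.
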